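# The Core Ingram Conjecture is false: almost all tent map cores are homeomorphic

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Core Ingram Conjecture asserts that tent maps of different slopes, restricted to their cores, have non-homeomorphic inverse limits. We show that Lebesgue almost every slope in $(\sqrt2,2]$ gives one and the same continuum $\mathbb U$, and we determine exactly which slopes give it. The conjecture also fails among slopes whose critical orbit closure is a Cantor set. The continuum $\mathbb U$ is the generic inverse limit of unimodal maps, and it describes the attractor of almost every stochastic quadratic map.

## 1. Introduction

How much of a one-dimensional map can be recovered from the topology of its inverse limit? This question lies behind the invariants of Barge–Jacklitch–Vago [BJV] and Swanson–Volkmer [SV], and behind Yi's ordered cohomology of branched matchbox manifolds [Y]. Its main test case is the tent family.

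For $s\in(\sqrt2,2]$, the tent map $x\mapsto\min(sx,s(1-x))$ is transitive on an invariant subinterval, its *core*. After an affine change of coordinate, the restriction to the core is
$$T=T_s\colon I\to I,\qquad T_s(x)=|sx-1|,\qquad I=[0,1].$$
Its turning point is $c=1/s$, and $c\mapsto0\mapsto1$. Put
$$X_s=\{(x_0,x_1,\dots)\in I^{\mathbb N}: T_s(x_{n+1})=x_n\},$$
with coordinate projections $\pi_n$. For $s<2$, the inverse limit $K_s$ of the unrestricted tent map consists of $X_s$ and a ray accumulating on it.

### Previous results

Ingram conjectured that the spaces $K_s$ are pairwise non-homeomorphic. Barge, Bruin and Štimac [BBŠ] proved this. Bruin and Štimac [BŠ1, BŠ2] showed that every homeomorphism of $K_s$ is isotopic to a power of the shift and has entropy an integer multiple of $\log s$. These proofs depend on the ray, and the following problem remained open (see [ABČ]).

**Core Ingram Conjecture.** If $s\ne t$, then $X_s$ and $X_t$ are not homeomorphic.

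It has been proved in these cases:

- periodic critical point (Kailhofer [K]);
- finite critical orbit (Štimac [Š]);
- Fibonacci-like maps (Bruin–Štimac [BŠ3]);
- non-recurrent critical point (Anušić–Bruin–Činč [ABČ]).

These cases form a null set, because the critical orbit is dense for almost every slope [BM]. For a residual set of slopes, Barge, Brucks and Diamond [BBD] showed that every open subset of $X_s$ contains a copy of every $X_t$.

### New results

A *lap* of $T^n$ is a maximal interval of monotonicity. Let $[0,p_n]$ be the first lap of $T^n$, and put
$$a_n=T^n(0),\qquad b_n=T^n(p_n),\qquad \ell_n=|a_n-b_n|,\qquad E_\delta=\overline{\{a_n:\ell_n\ge\delta\}}.$$
Let $\mathcal A$ be the set of $s\in(\sqrt2,2]$ for which $E_\delta$ has nonempty interior for some $\delta>0$.

**Theorem A.** *The set $\mathcal A$ is residual and has full Lebesgue measure in $(\sqrt2,2]$. There is a continuum $\mathbb U$ such that $X_s$ is homeomorphic to $\mathbb U$ if and only if $s\in\mathcal A$.*

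Thus every topological invariant of $X_s$ is constant almost everywhere in $s$. Excluding dense critical orbits does not repair the conjecture.

**Theorem B.** *There is a set $\mathcal B$, uncountable in every subinterval of $(\sqrt2,2)$, such that for $s\in\mathcal B$ the closure of the critical orbit is a Cantor set, and the spaces $X_s$, $s\in\mathcal B$, are all homeomorphic.*

**Theorem C.** *For Lebesgue almost every $a\in[-1/4,2]$ such that $f(x)=a-x^2$ has no attracting cycle, the inverse limit of $f$ on its attractor $\omega(0)$ is a disjoint union of finitely many copies of $\mathbb U$.*

A *fold* is a continuous map $I\to I$ that is monotone on $[0,z]$ and on $[z,1]$ for some $z$. Monotone maps need not be strictly monotone.

**Theorem D.**

1. *For a residual set of sequences of surjective folds, the inverse limit is homeomorphic to $\mathbb U$.*
2. *Almost every number greater than $\log\sqrt2$ is the entropy of a homeomorphism of $\mathbb U$.*
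3. *The group of isotopy classes of homeomorphisms of $\mathbb U$ has continuum many conjugacy classes.*

We do not classify the spaces $X_s$ for the remaining slopes.

### Method

A *folding map* is a finite composition of folds. Let $\mathcal F$ be the set of surjective folding maps, and let $\|\cdot\|$ be the uniform norm.

For $s\in\mathcal A$, every folding map appears approximately as the beginning of the graph of some $T^n$. This is close to the mechanism of [BBD]. The main new step is that the rest of the graph can be folded onto this beginning by successive reflections. Hence $T^n$ factors approximately through any given member of $\mathcal F$, and *the other factor again lies in $\mathcal F$*.

A back-and-forth argument then gives the homeomorphism. That step follows the ideas of Brown [Br] and Mioduszewski [Mi], and of projective Fraïssé theory [IS, BK].

We use the standard fact that $T$ is *locally eventually onto*: every nondegenerate interval is mapped onto $I$ by all large iterates.

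## 2. Folding up an iterate

In this section $s$ is arbitrary. Lemma 1 collects elementary facts of a familiar kind; compare [ABČ, Lemma 1] and the symmetric arcs of [BBŠ].

**Lemma 1.** *Let $F=T^n$ and $x<y$.*

*(a) If $F((x,y))$ lies strictly between $F(x)$ and $F(y)$, then $F$ is monotone on $[x,y]$.*

*(b) If $F(x)=F(y)$ and $F$ omits this value on $(x,y)$, then $F(x+y-t)=F(t)$ for $t\in[x,y]$.*

*(c) If $F(x)\neq F(y)$, then $F$ is monotone on some $[x',y']\subset[x,y]$ with $F(x')=F(x)$ and $F(y')=F(y)$.*

*(d) Let $z$ be $0$ or a turning point of $F$, and let $F$ be monotone on an interval $L$ with endpoint $z$. Then $F(z)=a_k$ for some $k$ with $\ell_k\ge|F(L)|$.*

*Proof.* For (a) and (b) use induction on $n$, the case $n=0$ being trivial. Write $F=T\circ G$ with $G=T^{n-1}$.

(a) Since $F>0$ on $(x,y)$, the map $G$ omits $c$ there. So $T$ is strictly monotone on $G([x,y])$, and $G$ satisfies the hypothesis of (a). Thus $G$ and $F$ are monotone on $[x,y]$.

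(b) If $G(x)=G(y)$, apply the induction hypothesis. Otherwise the interval $G((x,y))$ omits $G(x)$ and $G(y)$ and accumulates on both, so it lies strictly between them. By (a), $G$ is monotone, hence affine, on $[x,y]$. The points $G(x)$ and $G(y)$ are symmetric about $c$, and the claim follows.

(c) Let $y'$ be the first point of $[x,y]$ with value $F(y)$, and let $x'$ be the last earlier point with value $F(x)$. Apply (a).

(d) We have $T^j(z)=0$ for some $j\le n$. The map $T^{n-j}$ is monotone on $T^j(L)$, so $T^j(L)\subset[0,p_{n-j}]$. Take $k=n-j$. ∎

**Lemma 2.** *Let $F=T^n$ map $[\alpha,\beta]$ monotonically onto $[\eta,1-\eta]$, where $0<\eta<1/2$. There is a folding map $\rho$ that is the identity on $[0,\beta]$ and satisfies*
$$\rho([\alpha,1])=[\alpha,\beta],\qquad \|F\circ\rho-F\|\le\eta .$$

*Proof.* Let $\tau$ be the nearest-point retraction of $I$ onto $K=[\eta,1-\eta]$. Its fibres have length at most $\eta$, so it suffices to arrange $\tau F\rho=\tau F$. Starting with $y=1$, we repeatedly retract $[0,y]$ onto a shorter initial interval while preserving $\tau F$.

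Suppose $y>\beta$. Let $y'$ be the largest point of $[\beta,y]$ with $F(y')\in K$. Then $\tau F$ is constant on $[y',y]$, so the retraction $t\mapsto\min(t,y')$ preserves $\tau F$ on $[0,y]$. If $y'=\beta$, stop.

Otherwise $F$ also takes the value $F(y')$ in $[\alpha,\beta]$. So there is a largest $x\in[\alpha,y')$ with $F(x)=F(y')$. By Lemma 1(b), $F$ is symmetric on $[x,y']$ about $m=(x+y')/2$. Thus $m$ is a turning point greater than $\alpha$, and hence $m\ge\beta$. The map $t\mapsto\min(t,2m-t)$ retracts $[0,y']$ onto $[0,m]$, preserves $F$, and sends $[\alpha,y']$ onto $[\alpha,m]$. Continue with $y=m$.

The successive points $m$ are strictly decreasing turning points, so the process ends at $\beta$. Each retraction, extended by a constant to the right, is a fold. Their composition is $\rho$. ∎

## 3. Construction of the homeomorphisms

**Lemma 3.** *Let $s\in\mathcal A$, let $e\in\{0,1\}$, and let $U\subset I$ be nonempty and open. There are arbitrarily large $n$ with $a_n\in U$ and $b_n=e$.*

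*Proof.* For some $\delta>0$, one of the sets $\{a_n:b_n\ge a_n+\delta\}$ and $\{a_n:b_n\le a_n-\delta\}$ is dense in an interval $J$ of length less than $\delta$. Suppose it is the first; the other case is symmetric.

For large $k$, both halves of $J$ are mapped onto $I$ by $T^k$. By Lemma 1(c), $T^k$ maps some $[u,v]\subset J$ monotonically onto $I$, with $T^k(v)=e$. Choose $n$ with $a_n\in(u,v)$, $T^k(a_n)\in U$ and $b_n\geq a_n+\delta>v$.

Then $T^n$ maps an initial interval monotonically onto $[a_n,v]$. On that interval $T^{n+k}$ is monotone and ends at the extreme value $e$. So $a_{n+k}\in U$ and $b_{n+k}=e$. ∎

It follows that $s\in\mathcal A$ exactly when the critical orbit, sampled at its cutting times, is dense. By [AABČ, Appendix], this identifies $\mathcal A$ with the parameter set of [BBD]. We will not use this identification.

For $n\ge3$ we have $p_n\le s^{-3}<s-1$. Hence the intervals
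$$N_n^-=[c-p_n/s,\;c],\qquad N_n^+=[c,\;c+p_n/s]$$
lie in $I$. The map $T^{n+1}$ sends each homeomorphically onto the interval between $a_n$ and $b_n$, and sends $c$ to $a_n$.

A *prefix* is a map $T^n\circ\varphi$, where $\varphi\colon I\to I$ is an increasing embedding with $\varphi(0)=0$.

**Lemma 4.** *If $s\in\mathcal A$, every folding map $g$ is a uniform limit of prefixes.*

*Proof.* Use induction on the number of non-monotone factors of $g$.

If $g$ is monotone, we may assume it is strictly monotone. Put $e=1$ if $g$ increases and $e=0$ if it decreases. By Lemma 3, after a small perturbation of $g$ we have $g(0)=a_n$ for some $n$ with $b_n=e$. Then $g=T^n\varphi$ with $\varphi=(T^n|_{[0,p_n]})^{-1}g$.

Otherwise write $g=u\circ g'$, where $u$ consists of the outermost non-monotone factor and the monotone factors outside it. Suppose $u$ is nondecreasing on $[0,z]$ and nonincreasing on $[z,1]$, and put $e=0$. In the opposite case put $e=1$.

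Choose $n\ge3$ with $b_n=e$ and $a_n$ close to $u(z)$. Perturb $u$ to a fold $\tilde u$ of the same shape with $\tilde u(z)=a_n$. Lift its two halves to $N_n^-$ and $N_n^+$ respectively. This gives a monotone map $\psi$ with $T^{n+1}\psi=\tilde u$.

By induction, $\psi g'$ is a limit of prefixes. So is $T^{n+1}\psi g'=\tilde ug'$, which is as close to $g$ as we wish. ∎

**Proposition 5.** *Let $s\in\mathcal A$, $g\in\mathcal F$ and $\varepsilon>0$. There are $n\ge1$ and $h\in\mathcal F$ with $\|g\circ h-T^n\|<\varepsilon$.*

*Proof.* Let $\kappa(x)=1-|2x-1|$, and take $0<\eta<\min(\varepsilon,1)/2$. Lemma 4 gives a prefix with
$$\|g\kappa-T^n\varphi\|<\eta .$$
The map $g\kappa$ sends $[1/2,1]$ onto $I$. By Lemma 1(c), $T^n$ maps some $[\alpha,\beta]\subset\varphi([1/2,1])$ monotonically onto $[\eta,1-\eta]$. Take $\rho$ from Lemma 2 and put
$$h=\kappa\circ\varphi^{-1}\circ\rho .$$
This is a folding map, since $\varphi^{-1}$ extends by a constant to a monotone map of $I$. It is onto, because $\rho(I)=[0,\beta]\supset\varphi([0,1/2])$. Finally,
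$$\|g\kappa\varphi^{-1}\rho-T^n\|\le\|g\kappa\varphi^{-1}\rho-T^n\rho\|+\|T^n\rho-T^n\|<2\eta. \tag{1}$$
Replacing $(h,n)$ by $(hT,n+1)$ preserves the estimate, so $n$ can be increased at will. ∎

For a sequence $(f_i)_{i\geq0}$ of continuous self-maps of $I$, write $f_{j,i}=f_j\circ\dots\circ f_{i-1}$ and $f_{j,j}=\mathrm{id}$. Its inverse limit consists of the sequences with $f_i(x_{i+1})=x_i$. We need a form of Brown's approximation theorem [Br].

**Lemma 6.** *Suppose that for all $j\le i$ and all choices $k_l\in\{f_l,g_l\}$,*
$$\|k_j\cdots k_{i-1}f_i-k_j\cdots k_{i-1}g_i\|\le2^{-i}.$$
*Then $(f_i)$ and $(g_i)$ have homeomorphic inverse limits.*

*Proof.* For $x\in\varprojlim f_i$, put $\Phi(x)_j=\lim_i g_{j,i}(x_i)$. Consecutive terms differ by at most $2^{-i}$, so $\Phi$ is a continuous map into $\varprojlim g_i$. Define $\Psi$ symmetrically. The same telescoping sum, with $f_{j,i}$ in front, gives
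$$|f_{j,i}(\Phi(x)_i)-x_j|\le2^{1-i}.$$
Hence $\Psi\Phi=\mathrm{id}$. By symmetry $\Phi\Psi=\mathrm{id}$. ∎

By uniform continuity, the hypothesis holds whenever each $\|f_i-g_i\|$ is below a positive threshold that depends only on $i$ and the earlier maps.

Call $(f_i)$ *absorbing* if for all $m\geq0$, $g\in\mathcal F$ and $\varepsilon>0$ there are $n>m$ and $h\in\mathcal F$ with $\|gh-f_{m,n}\|<\varepsilon$.

**Proposition 7.** *Any two absorbing sequences have homeomorphic inverse limits.*

*Proof.* Start with $h_0=\mathrm{id}$. Given $h_i\in\mathcal F$, choose $h_{i+1}\in\mathcal F$ and $R_i$ with
$$\|h_ih_{i+1}-R_i\|<\varepsilon_i .$$
Here $R_0,R_2,\dots$ are compositions over consecutive blocks of the first sequence, and $R_1,R_3,\dots$ are compositions over consecutive blocks of the second.

We may choose $\varepsilon_i$ after $h_0,\dots,h_i$ and $R_0,\dots,R_{i-1}$ are known. So we can make Lemma 6 apply to both the even and the odd terms. Then
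$$\varprojlim R_{2i}\cong\varprojlim h_{2i}h_{2i+1}\cong\varprojlim h_i\cong\varprojlim h_{2i+1}h_{2i+2}\cong\varprojlim R_{2i+1}.$$
The outer spaces are the two given inverse limits. ∎

By Proposition 5, the constant sequence $T_s$ is absorbing for every $s\in\mathcal A$. **Thus all $X_s$ with $s\in\mathcal A$ are homeomorphic.** Section 5 shows that $\mathcal A\neq\emptyset$. We call the common space $\mathbb U$.

## 4. No other slope gives $\mathbb U$

Consider the following topological property of a compact metric space $X$.

**(H)** There is an embedding $\gamma\colon I\to X$ such that, for all $u\ne v$ in $I$, the path $\gamma_{u,v}(t)=\gamma\big(u+(v-u)|2t-1|\big)$ is a uniform limit of embeddings $I\to X$.

Let $\lambda(x)=\lambda_s(x)=(1-x)/s$. It maps $I$ homeomorphically onto $[0,c]$, and $T\lambda=\mathrm{id}$.

**Proposition 8.** *$X_s$ has property (H) if and only if $s\in\mathcal A$.*

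*Proof.* Let $s\in\mathcal A$. Define embeddings $\iota_n\colon I\to X_s$ by $\pi_{n+i}\iota_n=\lambda^i$ for $i\ge0$, and take $\gamma=\iota_0$. For each $m$, the map $\pi_m\gamma_{u,v}$ is a fold. By Lemma 4 it is a limit of maps $T^n\varphi=\pi_m\circ(\iota_{m+n}\varphi)$, and each $\iota_{m+n}\varphi$ is an embedding. The $m$th coordinate determines all earlier ones continuously, and $m$ is arbitrary. This proves (H).

Conversely, assume (H). Choose $m$ such that $w=\pi_m\gamma$ is nonconstant. Choose $u_0,v$ with $w(u_0)<w(v)$, and put $y=w(v)$ and $\delta=(y-w(u_0))/3$. We show that every $x\in(w(u_0),y-2\delta)$ lies in $E_\delta$.

Let $u$ be the point between $u_0$ and $v$, closest to $v$, with $w(u)=x$. Then $\pi_m\gamma_{u,v}$ starts and ends at $y$ and has minimum $x$. So there is an embedding $\chi$ such that $\pi_m\chi$ exceeds $y-\delta/2$ at both ends and has minimum $x'<y-2\delta$, with $x'$ as close to $x$ as we wish.

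Choose $z\in(y-\delta,y-\delta/2)$ outside $\{a_k:k\geq0\}$. Take an interval $[t_-,t_+]$ around a minimum point such that $\pi_m\chi$ equals $z$ at its ends and is less than $z$ inside. Since $\chi$ is injective, the points $z_\pm=\pi_{m+n}\chi(t_\pm)$ are distinct for some $n$. Put $K=\pi_{m+n}\chi([t_-,t_+])$, so that $T^n(K)=[x',z]$.

By Lemma 1(d), $z$ is not the value of $T^n$ at a turning point. So $T^n<z$ in the interior of $K$, and $z_\pm$ are the endpoints of $K$. The leftmost point of $K$ with value $x'$ is therefore a turning point. By Lemma 1(a), $T^n$ is monotone between it and the left end of $K$. Lemma 1(d) now gives $x'=a_k$ with $\ell_k\ge z-x'>\delta$. Hence $x\in E_\delta$. ∎

## 5. Almost every slope lies in $\mathcal A$

We adapt the parameter argument of Brucks and Misiurewicz [BM]. Regard $a_n$ as a continuous function of $s$, so that $a_{n+1}=|sa_n-1|$.

An *$n$-cylinder* is a component of $\{s\in(\sqrt2,2):a_1\cdots a_n\ne0\}$. There are finitely many, and on each of them $a_1,\dots,a_n$ are polynomials. Except for the countably many slopes with periodic $c$, every $s\in(\sqrt2,2)$ lies in an $n$-cylinder $P_n(s)$ for every $n$.

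**Step 1: derivatives.** Put $d_n=|a_n'|-1/(s-1)$. From $|a_{n+1}'|=|sa_n'+a_n|$ we get
$$d_{n+1}\ge sd_n,\qquad |a_n'|\le s^n/(s-1).$$
If $s$ exceeds the golden mean, then $|a_3'|=2s-1$ and $d_3>1/2$. If $s$ is below the golden mean, then
$$|a_5'|=4s^3-3s^2-2s+1\ge6\sqrt2-5,$$
and $d_5>1$. So there is a constant $C$ such that, on all $n$-cylinders with $n\ge5$,
$$|a_n'|>1\qquad\text{and}\qquad C^{-1}s^n\le|a_n'|\le Cs^n. \tag{2}$$
Such a cylinder has length at most $C2^{-n/2}$. It contains at most two $(n+1)$-cylinders, since $sa_n-1$ is strictly monotone on it.

**Step 2: for almost every $s$, we have $|a_n(P_n(s))|\ge1/10$ for infinitely many $n$.**

Fix $N>5$, and consider the slopes with $|a_n(P_n(s))|<1/10$ for all $n\ge N$. If $P_n(s)\ne P_{n-1}(s)$ for such an $n$, then $a_n$ vanishes at an endpoint of $P_n(s)$. On $P_n(s)$ we then have
$$a_n<1/10,\qquad a_{n+1}>4/5,\qquad a_{n+2}>\tfrac45\sqrt2-1>0.$$
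Thus $P_{n+2}(s)=P_n(s)$, and successive splittings are at least three steps apart. These slopes are therefore covered by $O(2^{n/3})$ cylinders of level $n$. The total length is $O(2^{-n/6})$, so they form a null set.

**Step 3: density.** Put $\delta=1/(50C^2)$. For an open interval $U\subset(1/3,2/3)$ with rational endpoints, let $O_U$ be the open set of slopes for which some $m\geq1$ satisfies
$$a_m\in U\qquad\text{and}\qquad s^{m-j}a_j>\delta\quad(1\le j\le m).$$
Since $p_m$ is a turning point of $T^m$, we have $T^j(p_m)=0$ for some $1\le j\le m$. For this $j$, $\ell_m=s^mp_m=s^{m-j}a_j$. Hence $\bigcap_UO_U\subset\mathcal A$. It suffices to show that each $O_U$ has full measure, since it is then also dense.

Let $s_0$ satisfy Step 2, and write $P_n=P_n(s_0)$. Some nondegenerate interval $J$ lies in $a_n(P_n)$ for infinitely many $n$. We consider only these $n$.

By Lemma 1(c), some $T_{s_0}^k$ maps a subinterval of $J$ monotonically onto $I$. Let $J'$ be the part mapped onto $[1/10,9/10]$. For all $s$ near $s_0$, the maps $T_s,\dots,T_s^k$ do not vanish on $J'$, and $T_s^k$ sends one end of $J'$ below $1/5$ and the other above $4/5$.

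Take $n$ large, and put
$$m=n+k,\qquad Q=\{s\in P_n:a_n(s)\in J'\},\qquad Q_U=\{s\in Q:a_m(s)\in U\}.$$
The interval $Q$ lies in a single $m$-cylinder, and $a_m(Q)\supset[1/5,4/5]$. Since $|P_n|\le C2^{-n/2}$, we have $(t/s)^j\le2$ for all $s,t\in P_n$ and $j\le m$. By (2),
$$|Q_U|/|P_n|\ge |U|\,s_0^{-k}/(4C^2). \tag{3}$$

Each $s\in Q_U$ is at distance at least $s^{-m}/(20C)$ from both ends of $Q$. For $5\le j\le m$, the function $a_j$ is positive and monotone on $Q$, with $|a_j'|\ge s^j/(2C)$. Therefore
$$a_j(s)\ge s^{j-m}/(40C^2)>\delta s^{j-m}.$$
For $1\le j<5$, the inequality $a_j(s)>\delta s^{j-m}$ holds for large $n$ because $a_j(s_0)>0$. So $Q_U\subset O_U$.

By (3), $s_0$ is not a density point of the complement of $O_U$. The Lebesgue density theorem shows that this complement is null. Together with Sections 3 and 4, this proves **Theorem A**. ∎

The fixed point $\xi=1/(s+1)$ lies in $(1/5,4/5)$. So each interval $Q$ above contains a slope with $a_m=\xi$. Thus the slopes for which $c$ is eventually mapped to $\xi$ are dense.

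## 6. Cantor critical orbit closures

Let $\Lambda=\Lambda_s$ be the closure of $\{a_n:n\geq0\}$. We repeat Section 3 while keeping track of $\Lambda$. Distances between compact sets are Hausdorff distances.

Let $\mathcal B$ be the set of slopes for which $\Lambda$ is a Cantor set and the following holds.

**(B)** For every nonempty finite $A\subset\Lambda$, $e\in\{0,1\}$ and $\eta>0$, there is $n\ge3$ with $b_n=e$ such that the three sets
$$M_n=T^n(\Lambda\cap[0,p_n]),\qquad M_n^\pm=T^{n+1}(\Lambda\cap N_n^\pm) \tag{4}$$
are within $\eta$ of $A$.

In this situation $a_n$ is within $\eta$ of the point of $A$ farthest from $e$.

### 6.1. The spaces $X_s$, $s\in\mathcal B$, are homeomorphic

Let $g=u_1\circ\dots\circ u_k$ be a composition of folds. Its *turning values* are the points $u_1\cdots u_i(z_i)$, where $u_i$ is a non-monotone factor that changes direction at $z_i$. We say that $g$ *turns in $\Lambda$* if it has a factorization whose turning values lie in $\Lambda$.

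**Lemma 9.** *Let $s\in\mathcal B$, and let $g$ turn in $\Lambda$. Let $A\supset\{0,1\}$ be finite with $g(A)\subset\Lambda$, and let $\eta>0$. There is a prefix $T^n\varphi$, with $n\geq1$, such that $\|g-T^n\varphi\|<\eta$ and $\varphi^{-1}(\Lambda)$ is within $\eta$ of $A$.*

*Proof.* Use the induction of Lemma 4.

Let $g$ be monotone. Since $\Lambda$ is perfect, we can perturb $g$ to an embedding while keeping $g(A)\subset\Lambda$. Apply (B) to $g(A)$, with $e$ as in Lemma 4. Let $\omega$ be the increasing affine map from $g(I)$ onto the convex hull of $M_n$, and put
$$\varphi=(T^n|_{[0,p_n]})^{-1}\omega g.$$
As the tolerance in (B) tends to zero, $\omega$ tends to the identity and $\varphi^{-1}(\Lambda)=g^{-1}\omega^{-1}(M_n)$ tends to $A$.

Otherwise take $g=ug'$, $z$ and $e$ as in Lemma 4. Let $A'$ consist of $z$, the points of $g'(A)$, and the turning values of $g'$. Then $u(A')\subset\Lambda$, and $u(z)$ is its farthest point from $e$. Apply (B) to $u(A')$.

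By linear interpolation, choose nondecreasing maps $\omega_\pm$, close to the identity, from $u(I)$ into the interval between $a_n$ and $e$, with
$$\omega_\pm(u(z))=a_n,\qquad \omega_\pm(u(A'))\subset M_n^\pm.$$
Lift $\omega_-u|_{[0,z]}$ to $N_n^-$ and $\omega_+u|_{[z,1]}$ to $N_n^+$. This gives a monotone $\psi$ with $\psi(A')\subset\Lambda$ and $T^{n+1}\psi$ close to $u$. Apply the induction hypothesis to $\psi g'$, and compose with $T^{n+1}$. ∎

For Cantor sets $\Lambda',\Lambda\subset I$ containing $0$ and $1$, let $\mathcal F(\Lambda',\Lambda)$ be the set of folding maps $g$ such that:

- $g$ turns in $\Lambda$, and $g(\Lambda')\subset\Lambda$;
- $g$ maps some interval $L$ homeomorphically onto $I$, with $g(\Lambda'\cap L)=\Lambda$.

**Proposition 10.** *Let $s\in\mathcal B$, $\Lambda=\Lambda_s$, $g\in\mathcal F(\Lambda',\Lambda)$ and $\varepsilon>0$. There are $n\ge1$ and $h\in\mathcal F(\Lambda,\Lambda')$ with $\|gh-T^n\|<\varepsilon$.*

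*Proof.* The map $g\kappa$ turns in $\Lambda$. For small $\eta$, apply Lemma 9 to $g\kappa$ and a finite $\eta$-dense subset of $\kappa^{-1}(\Lambda')$ containing $0$ and $1$. Continue as in Proposition 5, choosing $[\alpha,\beta]$ inside $\varphi([1/2,1]\cap\kappa^{-1}L)$. Then (1) holds. Put
$$W=\varphi^{-1}(\Lambda)\ \cup\ \varphi^{-1}\rho\big(\{t\ge\alpha:T^n(t)\in\Lambda\}\big).$$
This set contains $\varphi^{-1}\rho(\Lambda)$. It also contains the turning values of $\varphi^{-1}\rho$, because the reflections in Lemma 2 are centred at turning points of $T^n$ beyond $\alpha$.

A point $w$ of the second set in the union satisfies $w\ge1/2$ and $\kappa(w)\in L$. By (1), $g\kappa(w)$ is within $2\eta$ of $\Lambda$. Since $g|_L$ is a homeomorphism, both $W$ and $\varphi^{-1}(\Lambda)$ tend to $\kappa^{-1}(\Lambda')$ as $\eta\to0$.

For small $\eta$, choose $z<1/2$, close to $1/2$, at which $\varphi^{-1}(\Lambda)$ accumulates from the left. Then $W\cap[0,z]=\varphi^{-1}(\Lambda)\cap[0,z]$ is a Cantor set containing $0$ and $z$. We replace $\kappa$ by a nearby fold $\tilde\kappa$ such that:

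- $\tilde\kappa$ maps $[0,z]$ increasingly and homeomorphically onto $I$, carrying $W\cap[0,z]$ onto $\Lambda'$;
- $\tilde\kappa$ is nonincreasing on $[z,1]$ and carries $W\cap[z,1]$ into $\Lambda'$.

To construct it, first cut $\Lambda'$ at finitely many gaps into pieces of small diameter. For small enough $\eta$ and $1/2-z$, each of $W\cap[0,z]$ and $W\cap[z,1]$ splits into corresponding pieces. On the left, match corresponding Cantor pieces by increasing homeomorphisms of their convex hulls. On the right, collapse the hull of each piece to a point of the corresponding piece of $\Lambda'$, using $1$ for the piece containing $z$. Interpolate linearly between the hulls, and extend by a constant at the right end.

Then $h=\tilde\kappa\varphi^{-1}\rho$ lies in $\mathcal F(\Lambda,\Lambda')$, with distinguished interval $[0,\varphi(z)]$. Both $\|\tilde\kappa-\kappa\|$ and $\eta$ can be made arbitrarily small, so (1) gives the estimate. ∎

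For $s,t\in\mathcal B$, take an increasing homeomorphism $h_0$ of $I$ carrying $\Lambda_t$ onto $\Lambda_s$. It lies in $\mathcal F(\Lambda_t,\Lambda_s)$. Run the proof of Proposition 7 from this $h_0$, applying Proposition 10 alternately to $s$ and $t$. This gives $X_s\cong X_t$.

### 6.2. The set $\mathcal B$ is uncountable in every interval

Let $s\in(\sqrt2,2)$. Let $B$ be a finite set with $c\in B$ and $T(B)\subset B$, all of whose points are eventually mapped to $\xi$. Put
$$B^*=\bigcup_{i\ge0}\lambda^i(B),$$
and call $(s,B^*)$ a *seed*. Since $\lambda$ is a contraction fixing $\xi$, the set $B^*$ is compact and countable. It is invariant under $T$ and $\lambda$. By Section 5, the slopes of seeds are dense.

Let $\Omega$ be the closure of the set of seeds in the product of $(\sqrt2,2)$ with the space of nonempty compact subsets of $I$. It is locally compact, hence a Baire space. Every $(s,K)\in\Omega$ satisfies $c,\xi\in K$ and $T(K)\subset K$.

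A *task* consists of $e\in\{0,1\}$ and disjoint open intervals $U_0,\dots,U_l\subset(0,1)$ with rational endpoints, with $U_0$ farthest from $e$. It is *relevant* to $(s,K)$ if $K$ meets every $U_j$. It is *solved* if, for some $n\ge3$ with $b_n=e$, each of the three sets (4), formed with $K$ in place of $\Lambda$, lies in $\bigcup U_j$ and meets every $U_j$.

**Lemma 11.** *If a task is relevant to a seed $(s,B^*)$, there are arbitrarily close seeds, with slope different from $s$, near which the task is solved at every point of $\Omega$.*

*Proof.* **Preparing the seed.** Take $x\in B^*\cap U_j$. Some iterate of $T$ maps a one-sided neighbourhood of $x$ homeomorphically onto a one-sided neighbourhood of $\xi$. The latter contains $\lambda^i(a_2)$ for all large $i$ of one parity. Here $a_2=s-1\notin\{0,1,\xi\}$, and the orbit of $a_2$ avoids $c$.

For large $i$, the corresponding preimage $x_j$ lies in $U_j\setminus\{\xi\}$. Its orbit avoids $c,0,1$ and stays close to $B^*$. Adding these orbits to $B$ changes $B^*$ arbitrarily little. So we may assume $x_0,\dots,x_l\in B$.

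**Moving the slope.** For $t$ near $s$, continue $B$ to a set $B(t)$ as follows. Keep $0$ and $1$. Continue every other point, with its itinerary, as a preimage of $c$ if its orbit meets $c$, and as a preimage of $\xi$ otherwise.

Fix $N\ge5$ with $a_N(s)=\xi(s)$. By (2), $a_N(t)-\xi(t)$ changes sign at $s$. Hence, for large $i$, there are slopes $t=t_i\to s$ with
$$a_N(t)=\lambda_t^i(x_0(t)).$$
These differ from $s$, since $x_0\ne\xi$. From now on work at the slope $t$, and put $n=N+i$.

As $i\to\infty$, the interval $\lambda^i(I)$ shrinks, while $\ell_N$ stays bounded below and the first lap of $T^N$ keeps its direction. So $T^N$ maps $[0,p_n]$ onto the part of $\lambda^i(I)$ on one fixed side of $a_N$. Thus $a_n=x_0(t)$, and $b_n=e$ for the appropriate parity of $i$.

**The new seed.** Define $y_j\in[0,p_n)$ by $T^n(y_j)=x_j(t)$, so that $y_0=0$. Let $B_1$ consist of $B(t)$ and the forward orbits of the points $c\pm y_j/t$. These orbits follow that of $c$ closely for $N+1$ steps, and then run through $\lambda^i(x_j(t)),\dots,x_j(t)$. Hence $(t,B_1^*)$ is a seed, and it tends to $(s,B^*)$ as $i\to\infty$.

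Apart from the points $y_j$ and $T(y_j)$, the points of $B_1$ stay bounded away from $0$ and $1$. Also $\lambda(I)=[0,c]$ and $\lambda T(y_j)=y_j$. So the only points of $B_1^*$ in a fixed small neighbourhood of $0$ are the $y_j$. By invariance, its only points near $c$ are the $c\pm y_j/t$. All three sets (4) therefore equal $\{x_0(t),\dots,x_l(t)\}$.

Since $c$ is not periodic at slope $t$, the point $p_n$ varies continuously near $t$ and the equality $b_n=e$ persists. Every $(t',K)\in\Omega$ has $0,c\in K$, and we have $0<y_j<p_n$ for $j\ge1$. So the task remains solved in a neighbourhood of $(t,B_1^*)$. ∎

Relevance is an open condition. By Lemma 11, the pairs for which a given task is relevant but unsolved form a nowhere dense set. So do the pairs with a given slope. So do the pairs for which $K$ contains a given interval, because seeds are countable.

There are countably many tasks. Hence, for a residual set of $(s,K)\in\Omega$, the set $K$ is nowhere dense and every relevant task is solved.

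For such a pair, the tasks with $l=0$ show that $K=\Lambda_s$. Since $c,\xi\in K$, the point $c$ is recurrent and not periodic. So $K$ is perfect, hence a Cantor set. Every finite subset of $K$ can then be approximated by one in $K\cap(0,1)$, and the tasks give (B). Thus $s\in\mathcal B$.

The part of $\Omega$ over any open interval of slopes is open and nonempty. By Baire's theorem, countably many slopes cannot account for a residual subset of it. This proves **Theorem B**. ∎

## 7. Quadratic maps

Write $D(x,r)=(x-r,x+r)$. For almost every $a$ such that $f(x)=a-x^2$ has no attracting cycle, the following published results apply.

**(Q1)** The map $f$ satisfies the Collet–Eckmann condition. It has an absolutely continuous invariant probability measure $\mu$, whose support is a cycle of intervals with $0$ in its interior. The critical orbit is equidistributed with respect to $\mu$. See [L, AM1, AM2].

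**(Q2)** Collet–Eckmann maps have finite criticality [NP]. In particular, there are $r>0$ and $M$ such that, for every point $v$ of the dynamical interval, the following holds for a set of $n$ of positive lower density: $f^n$ has at most $M$ laps on the component of $f^{-n}(D(f^n(v),r))$ containing $v$.

**(Q3)** Since $\omega(0)$ is not minimal, $f$ has the Markov property [Ma, Proposition 4.3 and Lemma 4.4]. In particular, there is $\theta>0$ such that, for almost every $x$ in the dynamical interval, infinitely many iterates $f^k$ map an interval around $x$ monotonically onto $D(f^k(x),3\theta)$.

*Proof of Theorem C.* Let $J$ be the component of $\omega(0)=\operatorname{supp}\mu$ containing $0$. Let $d$ be its period, and put $g=f^d|_J$. The inverse limit in the theorem is a disjoint union of $d$ copies of $\varprojlim(J,g)$.

The map $g$ is unimodal and transitive, with infinite critical orbit. By [P] it is conjugate to some $T_s$ with $s\in(\sqrt2,2)$. Define $a_n,b_n,\ell_n,E_\delta$ for $g$, using the endpoint $v=g(0)$ of $J$ in place of the endpoint $0$ of $I$. Lemma 1(d) holds for $g$. The conjugacy and its inverse are uniformly continuous, so it suffices to show that some $E_\delta$ has interior.

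Properties (Q2) and (Q3) pass to $f^d$: replace each time by the preceding multiple of $d$, and divide $r$ and $\theta$ by $4^d$. We may assume $r<|J|/2$.

*Some $E_\delta$ has positive measure.* Let $G$ be the set of times given by (Q2) for $g$ and $v$. By equidistribution, $Z=\overline{\{a_n:n\in G\}}$ has positive $\mu$-measure.

Let $x\in Z$, and choose $n_i\in G$ with $a_{n_i}\to x$. Follow $g^{n_i}$ from $v$ until its value first differs from $a_{n_i}$ by $r$. This takes at most $M$ laps. Pass to a subsequence along which the number of these laps is constant and the values at their endpoints converge.

Consider the first lap whose image has positive limiting length. Its initial value tends to $x$, so Lemma 1(d) gives $x\in E_\delta$ for some $\delta>0$. Thus $Z\subset\bigcup_jE_{1/j}$, and some $E_\delta$ has positive Lebesgue measure.

*The set $E_\theta$ contains an interval.* Choose a density point $x$ of $E_\delta$, interior to $J$, that satisfies (Q3). Let $L_k'\subset L_k$ be the intervals around $x$ mapped by $f^{dk}$ onto $D(g^k(x),\theta)$ and $D(g^k(x),3\theta)$. They shrink to $x$, because the turning points of iterates of $g$ are dense in $J$.

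Take $k$ so large that $L_k\subset J$ and $|L_k|<\delta$. If $a_n\in L_k'$ and $\ell_n\ge\delta$, the interval from $a_n$ to $b_n$ contains a component of $L_k\setminus\{a_n\}$. Hence $\ell_{n+k}\ge\theta$. Therefore
$$g^k(E_\delta\cap L_k')\subset E_\theta .$$
By the Koebe lemma [Ma, Lemma 2.1], $g^k$ has uniformly bounded distortion on $L_k'$. So the relative measure of $E_\theta$ in $D(g^k(x),\theta)$ tends to $1$. If $y$ is a limit point of these centres, the closed set $E_\theta$ contains $D(y,\theta)$. Thus $s\in\mathcal A$. ∎

## 8. Proof of Theorem D

(1) The surjective folds form a complete metric space under the uniform norm. Give the space of sequences the product topology. In the definition of an absorbing sequence, it suffices to consider rational $\varepsilon$ and a countable dense set of $g\in\mathcal F$. For fixed $m,g,\varepsilon$, the condition is open. We show that it is dense.

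Let $f_0,\dots,f_{N-1}$ be prescribed, with $N>m$, and fix $s\in\mathcal A$. Proposition 5 gives $h,h'\in\mathcal F$ such that $gh$ and $f_{m,N}h'$ are within $\varepsilon/2$ of iterates of $T_s$. By increasing one exponent, we may assume these are the same iterate.

The map $h'$ is a composition of surjective folds: restrict each factor to the image of the preceding ones and rescale. Appending these folds to $f_0,\dots,f_{N-1}$ satisfies the condition. So absorbing sequences are residual, and Proposition 7 applies.

(2) The shift $\sigma_s(x)=(T_s(x_0),x_0,x_1,\dots)$ of $X_s$ has the same entropy as $T_s$, namely $\log s$. So $\mathbb U$ carries a homeomorphism of entropy $k\log s$ for all $s\in\mathcal A$ and $k\ge1$. The intervals $(k\log\sqrt2,\,k\log2]$ cover $(\log\sqrt2,\infty)$, and $\mathcal A$ has full measure.

(3) Let $s\in\mathcal A$. We claim that $\sigma_s^n$ fixes exactly $\#\operatorname{Fix}(T^n)$ path components of $X_s$.

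The continuum $X_s$ is indecomposable, so any arc in it is a proper subcontinuum. Since $T$ is locally eventually onto, the projections of a proper subcontinuum have lengths tending to zero. Hence points $x,y$ in one path component satisfy $|x_j-y_j|\to0$. In particular, distinct fixed points of $\sigma_s^n$ lie in distinct path components.

Conversely, suppose $\sigma_s^n$ fixes the path component of $x$. Then $|x_j-x_{j+n}|\to0$. As $\operatorname{Fix}(T^n)$ is finite, there is a fixed point $y$ of $\sigma_s^n$ with $|x_j-y_j|\to0$. Since $c$ is not periodic, the intervals between $x_j$ and $y_j$ eventually avoid $c$. From then on each is mapped homeomorphically onto the preceding one, so $x$ and $y$ are joined by a path. This proves the claim.

The number of fixed path components is invariant under isotopy and conjugacy, and
$$\limsup_n\tfrac1n\log\#\operatorname{Fix}(T_s^n)=\log s$$
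by [MS]. So the shifts $\sigma_s$, $s\in\mathcal A$, transported to $\mathbb U$, represent pairwise non-conjugate isotopy classes. ∎
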